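# Klee's problem in every dimension: the mean volume of a random polytope in a simplex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a finite formula, valid for all $d$ and $N$, for the expected volume of the convex hull of $N$ uniform random points in a $d$-simplex of unit volume. The value is a polynomial in $\pi^2$ with rational coefficients, of degree at most $(d-1)/2$. We prove the same for every integer moment of the volume of a random simplex in a simplex, as conjectured by Beck. We also determine all the constants in Reitzner's asymptotic formula for the expected $f$-vector of a random polytope in a polytope.

## 1. Introduction

### 1.1 Previous results

Let $V(d,N)$ be the expected volume of the convex hull of $N\ge d+1$ independent uniform points in a $d$-simplex of volume one. For $N=d+1$, let $v_d^{(k)}$ be the $k$-th moment of this volume, and put $v_d=v_d^{(1)}$. The problem of finding $v_d$ goes back to Klee [Kl]. It is also Sylvester's problem for the simplex, since $d+2$ points are in convex position with probability $1-(d+2)v_d$.

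The values $v_1=1/3$ and $v_2=1/12$ are classical, and Buchta [Bu1] found $V(2,N)$. Buchta and Reitzner [BR1] and Mannion [Ma] proved
$$v_3=\frac{13}{720}-\frac{\pi^2}{15015},$$
and $V(3,N)$ was determined in [BR2].

The best previous results in higher dimensions are due to Beck [Be]. He expressed $v_d^{(k)}$ as an integral over hyperplane sections and used computer algebra to obtain $v_4,v_5,v_6$ and several higher odd moments. In [Be, §5] he conjectured that
$$v_d^{(k)}\in\mathcal P_d:=\sum_{0\le j\le (d-1)/2}\mathbb Q\,\pi^{2j}.\tag{1}$$
It is also known that $V(d,d+2)=\frac{d+2}{2}v_d$ [Bu2]. To my knowledge, no evaluation was known of $v_d$ for $d\ge7$, or of $V(d,N)$ for $d\ge4$ and $N\ge d+3$.

A related problem concerns face numbers. Let $K$ be a $d$-polytope, $d\ge 2$, with $\operatorname{flag}(K)$ complete flags. Let $K_N$ be the convex hull of $N$ independent uniform points in $K$. Reitzner [Re, Theorem 8] proved that
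$$\mathbb E f_k(K_N)\sim c_{d,k}\operatorname{flag}(K)(\log N)^{d-1},\qquad 0\le k\le d-1,\tag{2}$$
with constants independent of $K$. The vertex constant $c_{d,0}$ is known [AW, BB]. For simple $K$ with $r$ vertices, Affentranger and Wieacker [AW] proved
$$\mathbb E f_{d-1}(K_N)\sim r\,\frac{d^d}{d!}\,v_{d-1}(\log N)^{d-1}.\tag{3}$$
Together with the Dehn–Sommerville equations, these results determine the whole vector $(c_{d,k})_k$ only for $d\le5$. The analogous constants for smooth bodies were found by Kabluchko [K1, K2].

### 1.2 New results

Put $n=d+1$ and $\lambda=(\lambda_0,\dots,\lambda_d)$. Write $\partial_i=\partial/\partial\lambda_i$, $\theta_i=\lambda_i\partial_i$ and $\varpi=\lambda_0\cdots\lambda_d$. For $1\le p\le d$ and $k\ge0$ define
$$h_{p,k}(\lambda)=\sum_{i<p}\frac{\lambda_i^{d+k}}{\prod_{j\ne i}(\lambda_i-\lambda_j)},\qquad G_p=h_{p,0},\qquad \operatorname{MA}(G)=\det(\theta_i\theta_jG)_{1\le i,j\le d}.$$

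For a permutation $\sigma\in S_d$, put $\sigma(0)=0$ and
$$\kappa(\sigma)=\sum_{m=1}^d(d+1-m)\operatorname{sgn}\bigl(\sigma(m)-\sigma(m-1)\bigr).$$
Define rational numbers $b_j(\sigma)$ by
$$\frac{\cos(\kappa(\sigma)t)}{\sin t\,\sin 2t\cdots\sin dt}=\sum_{j\ge0}b_j(\sigma)\,t^{2j-d}.$$
Let $\operatorname{Res}_\sigma$ denote the following operation: substitute $u_{\sigma(m)}=z_1+\dots+z_m$, then take residues at $z_1=0,\dots,z_d=0$, in this order.

For a rational function $F(\lambda)$ over $\mathbb Q$, homogeneous of degree zero and with poles only on the hyperplanes $\lambda_i=\lambda_j$, set
$$\Lambda(F)=\sum_{0\le j<d/2}\pi^{2j}\sum_{\sigma\in S_d}b_j(\sigma)\operatorname{Res}_\sigma\left[\frac{(-u_1-\dots-u_d)^{d-2j}}{(d-2j)!}\,F(1,e^{u_1},\dots,e^{u_d})\right].\tag{4}$$
The bracket is a power series over $\mathbb Q$ divided by a product of linear forms $z_a+\dots+z_b$. Each residue is therefore a rational number, obtained from finitely many Taylor coefficients. In particular, $\Lambda(F)\in\mathcal P_d$. Finally, put
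$$I_{n,p}(m)=(-1)^{n-p}\,\Lambda\bigl(G_p^{\,m}\operatorname{MA}(G_p)\bigr),$$
where the first index records the number of variables $\lambda_i$.

**Theorem 1.** For all $d\ge1$ and $N\ge d+1$,
$$V(d,N)=\frac{N!}{(N-d)!\,(d+1)^d}\sum_{p=1}^d\binom{d+1}{p}I_{d+1,p}(N-d).$$
In particular, $V(d,N)\in\mathcal P_d$.

**Theorem 2.** Beck's conjecture (1) holds for all integers $d,k\ge1$. For odd $k$,
$$v_d^{(k)}=\frac{k!}{\bigl(n(n+1)\cdots(n+k-1)\bigr)^n}\sum_{p=1}^d(-1)^{n-p}\binom np\Lambda\bigl(\varpi\,h_{p,k}D_{p,k}\bigr),$$
where
$$D_{p,k}=\lambda_0^{-k-1}\sum_{\tau_0,\dots,\tau_k\in S_d}\operatorname{sgn}(\tau_0\cdots\tau_k)\prod_{r=1}^d\partial_{\tau_0(r)}\cdots\partial_{\tau_k(r)}h_{p,k}.$$

**Theorem 3.** For all $d\ge2$ and $0\le k\le d-1$, the constants in (2) are
$$c_{d,k}=\frac1{(d-1)!}\binom d{k+1}\sum_{p=1}^{d-1}\binom{k+1}{p}I_{d,p}(1).$$
In particular, $c_{d,k}\in\mathcal P_{d-1}$.

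These formulas contain no integrals or infinite sums. The cost of evaluating them grows quickly with $d$, and I do not tabulate $v_d$ for $d\ge7$.

### 1.3 Method

Our method resembles Kabluchko's recursive scheme for the angles of random simplices [K1]. There the unknown integral is not evaluated directly. It is shown to be the leading term of a linear relation whose other terms are quantities of the same kind, with fewer points and a shifted parameter. This triangular system is solved by a sum over chains, and the powers of $\pi$ are read off from the solution.

Kabluchko's relation rests on the Gauss–Bonnet formula and the rotation invariance of beta distributions. The simplex has no such invariance. In Section 2 we obtain a relation of the same shape from Cauchy's theorem, and (4) is the resulting sum over chains. Theorem 3 also follows the pattern of [K1], where face numbers are obtained from angle sums of a typical facet.

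Three ingredients are borrowed. Lemma 7 is a Blaschke–Petkantschin formula, essentially Beck's section integral in homogeneous coordinates. Iterated residues against trigonometric kernels appear in Szenes's work on multiple Bernoulli series [Sz]. The face count in Section 5 is the usual $h$-vector argument [Mc].

## 2. A triangular relation

Let
$$O_p=\{\lambda\in\mathbb R^n:\lambda_i>0\text{ for }i<p,\ \lambda_j<0\text{ for }j\ge p\},$$
$$\mathcal R_p=\mathbb Q[\lambda_0,\dots,\lambda_d]\bigl[(\lambda_i-\lambda_j)^{-1}:i<p\le j\bigr].$$
If $O$ is an open orthant with signs $\varepsilon_i$, and $F$ is positively homogeneous of degree zero, write
$$\int_OF\,du=\int_{\mathbb R^d}F(\varepsilon_0,\varepsilon_1e^{u_1},\dots,\varepsilon_de^{u_d})\,du.$$
Normalizing a different coordinate gives the same integral, because the change of variables is unimodular.

**Proposition 4.** Let $R\in\mathcal R_p$ be homogeneous of degree $-n$, and let $F=\varpi R$. If $\int_{O_p}|F|\,du<\infty$, then
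$$\int_{O_p}F\,du=\Lambda(F).$$

We first set up the recursion. Write $\operatorname{osc}x=\max_jx_j-\min_jx_j$. Let $S\subseteq\{0,\dots,d\}$ be nonempty. Call a function $\Phi$ of $u\in\mathbb C^S$ *admissible with exponents* $(s_j)\in\mathbb R^S$ if it satisfies three conditions:

* It is holomorphic off the hyperplanes $u_i-u_j\in2\pi\mathrm i\mathbb Z$, $i\ne j$, and invariant under adding a constant to all coordinates.
* For every $j$, $\Phi(u+2\pi\mathrm ie_j)=e^{2\pi\mathrm is_j}\Phi(u)$.
* For some $\eta>0$, $\Phi(u)=O(e^{-\eta\operatorname{osc}\operatorname{Re}u})$ on every set where $\operatorname{Im}u$ is bounded and all $u_i-u_j$, $i\ne j$, are bounded away from $2\pi\mathrm i\mathbb Z$.

Fix heights $0=y_0<y_1<\dots<y_d<2\pi$. Let $J(\Phi)$ be the integral of $\Phi(x+\mathrm iy)$ over $x\in\mathbb R^S$, with any one coordinate of $x$ set to zero. If $|S|=1$, then $\Phi$ is constant and $J(\Phi)$ is its value.

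**Lemma 5.** Let $\Phi$ be admissible, $|S|\ge2$, and $a\in S$. For $b\ne a$, the function $\Phi_{a\to b}=\operatorname{Res}_{u_a=u_b}\Phi$ is admissible on $S\setminus\{a\}$. Its exponent at $b$ is $s_a+s_b$, and its other exponents are unchanged. If $s_a\notin\mathbb Z$, then
$$J(\Phi)=-\frac{\pi}{\sin\pi s_a}\sum_{b\in S\setminus\{a\}}e^{-\pi\mathrm is_a\operatorname{sgn}(b-a)}J(\Phi_{a\to b}).\tag{5}$$

*Proof.* Suppose the variables other than $u_a$ are $\delta$-separated modulo $2\pi\mathrm i$, with $\delta<1$. The residue is then an integral over the circle $|u_a-u_b|=\delta/2$, on which all variables are $\delta/2$-separated. This gives the first and third conditions. Shifting $u_b$ also shifts the circle, which gives the exponents.

Now fix the variables other than $u_a$ on their lines of integration. The strip $y_a<\operatorname{Im}u_a<y_a+2\pi$ contains one possible singularity for each $b\neq a$. It lies at $u_b$ if $b>a$, and at $u_b+2\pi\mathrm i$ if $b<a$. Apply the residue theorem to the strip and integrate over the remaining variables. The exponential decay justifies both steps and gives
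$$(1-e^{2\pi\mathrm is_a})J(\Phi)=2\pi\mathrm i\Bigl(\sum_{b>a}J(\Phi_{a\to b})+e^{2\pi\mathrm is_a}\sum_{b<a}J(\Phi_{a\to b})\Bigr).$$
This is (5). ∎

*Proof of Proposition 4.*

**Step 1: integrability forces exponential decay.** Write $F=P/Q$, where $Q=\prod_{i<p\le j}(\lambda_i-\lambda_j)^M$ and $P$ is a homogeneous polynomial of the same degree. Put $\lambda_j=e^{u_j}$. Suppose that
$$\operatorname{dist}(u_i-u_j,2\pi\mathrm i\mathbb Z)\ge\delta\qquad(i<p\le j).\tag{6}$$
Then $|Q|$ is comparable to $\prod_{i<p\le j}\max(|\lambda_i|,|\lambda_j|)^M$, with constants depending on $\delta$. Condition (6) holds on $O_p$ with $\delta=\pi$.

Consider a sector $|\lambda_{\tau(0)}|\ge\dots\ge|\lambda_{\tau(d)}|$, and put $t_m=\lambda_{\tau(m)}/\lambda_{\tau(m-1)}$. In this sector the product of maxima is the modulus of a monomial. Dividing $P$ by that monomial gives a Laurent polynomial $L(t_1,\dots,t_d)$, and $|F|$ is comparable to $|L|$ under (6).

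On the part of $O_p$ in this sector, the $t_m$ have fixed signs, $0<|t_m|\le1$, and $du=\prod d|t_m|/|t_m|$. If the lowest exponent of some $t_m$ in $L$ were nonpositive, the $t_m$-integral of $|L|$ would diverge for almost all values of the other variables. Hence $L$ is a polynomial divisible by $t_1\cdots t_d$. For all complex $u$ satisfying (6), it follows that
$$|F(e^u)|\le C_\delta\,e^{-\operatorname{osc}\operatorname{Re}u}.\tag{7}$$

**Step 2: solving the recursion.** The orthant $O_p$ corresponds to the heights $\operatorname{Im}u_j=0$ for $j<p$ and $\operatorname{Im}u_j=\pi$ for $j\ge p$. Choose the increasing heights $y_j$ within distance $1$ of these. By (7), we can move the contours to these heights one at a time without meeting a pole.

For small real $s$, the function
$$\Phi_s(u)=F(e^u)\exp\Bigl(-s\sum_{j=1}^d(u_j-u_0)\Bigr)$$
is admissible with exponents $(ds,-s,\dots,-s)$. By dominated convergence,
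$$\int_{O_p}F\,du=J(\Phi_0)=\lim_{s\to0}J(\Phi_s).$$

For small $s\ne0$, apply (5) with $a=0$. In the term $b=\sigma(1)$, apply it again with $a=\sigma(1)$, and continue in this way. At step $m$ we have $a=\sigma(m-1)$ and $s_a=(d+1-m)s$. In the coordinates $z_m=u_{\sigma(m)}-u_{\sigma(m-1)}$, the residue at that step is $-\operatorname{Res}_{z_m=0}$. After $d$ steps we obtain
$$J(\Phi_s)=\prod_{m=1}^d\frac{\pi}{\sin\pi ms}\sum_{\sigma\in S_d}e^{-\pi\mathrm i\kappa(\sigma)s}\operatorname{Res}_\sigma\bigl[e^{-s(u_1+\dots+u_d)}F(1,e^{u_1},\dots,e^{u_d})\bigr].$$

Each iterated residue is an integral over a torus $|z_m|=\epsilon_m$, with $\epsilon_1\ll\dots\ll\epsilon_d\ll1$. It is entire in $s$ and has rational Taylor coefficients. Take real parts and extract the constant term at $s=0$. The result is (4), together with an extra term $j=d/2$ when $d$ is even.

**Step 3: the extra term vanishes.** It suffices to show that $\operatorname{Res}_\sigma F(1,e^{u_1},\dots,e^{u_d})=0$. Put $\zeta_j=e^{u_j}-1$. Up to a constant factor, this residue is the integral of
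$$R(1,1+\zeta_1,\dots,1+\zeta_d)\,d\zeta_1\wedge\dots\wedge d\zeta_d$$
over a compact torus on which $Q\ne0$.

The denominator $Q$ is homogeneous in $\zeta$ of its original degree, and the substitution does not increase the degree of the numerator. The coefficient of the form is therefore a finite sum of homogeneous functions $R_q(\zeta)$ with denominator $Q$ and degrees $q\le-d-1$. Euler's identity gives
$$\sum_j\frac{\partial}{\partial\zeta_j}(\zeta_jR_q)=(q+d)R_q.$$
Since $q+d\ne0$, the form is exact, and its integral is zero. ∎

## 3. Hyperplane sections

Let $X=(X_0,\dots,X_d)$ have independent standard exponential coordinates. Then $X=SY$, where $S=\sum X_i$ has the Gamma distribution of shape $n$, and $Y$ is independent of $S$ and uniform on
$$\Delta_d=\Bigl\{y\in\mathbb R_+^n:\sum y_i=1\Bigr\}.$$
Normalize $\Delta_d$ to have volume one. The simplex spanned by $y^0,\dots,y^d\in\Delta_d$ then has volume $|\det(y^0,\dots,y^d)|$.

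For $\lambda$ with nonzero coordinates, define the measure
$$L_\lambda[g]=\frac1{|\lambda|}\int_{\lambda^\perp\cap\mathbb R_+^n}g(x)\,e^{-\sum x_i}\,dx,$$
where $dx$ is Euclidean measure on $\lambda^\perp$. It vanishes when all the $\lambda_i$ have the same sign.

**Lemma 6.** We have $h_{p,k}\in\mathcal R_p$. For $\lambda\in O_p$, $k\ge1$ and multi-indices $\alpha$ with $|\alpha|=k+1$,
$$\mathbb P(\lambda\cdot X>0)=G_p,\qquad\mathbb E(\lambda\cdot X)_+^k=k!\,h_{p,k},\qquad L_\lambda[x^\alpha]=\partial^\alpha h_{p,k}.$$

*Proof.* For $i,i'<p$, the simple poles along $\lambda_i=\lambda_{i'}$ in the terms $i$ and $i'$ of $h_{p,k}$ cancel. Thus $h_{p,k}\in\mathcal R_p$.

For distinct $\lambda_i$, partial fractions give
$$\mathbb Ee^{\mathrm it\lambda\cdot X}=\prod_j\frac1{1-\mathrm it\lambda_j}=\sum_j\frac{\lambda_j^d}{\prod_{l\ne j}(\lambda_j-\lambda_l)}\cdot\frac1{1-\mathrm it\lambda_j}.$$
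So the law of $\lambda\cdot X$ is a signed mixture of the laws of $\lambda_jX_0$. This proves the first two identities, which extend to all of $O_p$ by continuity.

Differentiating $k$ times gives $\partial^\beta h_{p,k}=\mathbb E[X^\beta\mathbf 1\{\lambda\cdot X>0\}]$ for $|\beta|=k$. To apply one more derivative $\partial_j$, first integrate out a coordinate other than $X_j$. Differentiating the endpoint of that integral gives $L_\lambda[x^\beta x_j]$. ∎

For $x^1,\dots,x^d\in\mathbb R^n$, define the cross product $w=w(x^1,\dots,x^d)$ by $w\cdot x=\det(x,x^1,\dots,x^d)$. Inside an expectation, $w$ denotes the cross product of $d$ independent copies of $X$.

If all $x^r$ lie in $\lambda^\perp$, then $w$ is parallel to $\lambda$. Hence, for odd $k$,
$$D_k(\lambda):=\lambda_j^{-k-1}L_\lambda^{\otimes d}\bigl[w_j^{k+1}\bigr]\tag{8}$$
does not depend on $j$. It is nonnegative, even, symmetric in the coordinates, and positively homogeneous of degree $-n-k$.

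**Lemma 7.** Let $k$ be odd. On $O_p$ we have $D_k=D_{p,k}\in\mathcal R_p$. If $\psi$ is a Borel function, positively homogeneous of degree $k$ and bounded on the unit sphere, then
$$\mathbb E[\psi(w)+\psi(-w)]=\sum_O\int_O\psi\,D_k\,|\varpi|\,du.\tag{9}$$
The sum is over all open orthants, and every integral converges absolutely.

*Proof.* We have $w_0=\det B$, where $B=(x^r_j)_{1\le r,j\le d}$. Expanding $(\det B)^{k+1}$ and applying Lemma 6 gives $D_k=D_{p,k}$ on $O_p$.

The same expansion for $w_j$ shows that $\lambda_j^{k+1}D_k\in\mathcal R_p$ for every $j$. Since $\lambda_0$ and $\lambda_1$ are coprime in the factorial ring $\mathcal R_p$, it follows that $D_k\in\mathcal R_p$.

For (9), first take $\psi\ge0$. Given $B$, substitute $(x_0^1,\dots,x_0^d)^{\mathsf T}=-B\lambda'$ with $\lambda'\in\mathbb R^d$. The Jacobian is $|\det B|$, and $w=(\det B)\lambda$ with $\lambda=(1,\lambda')$. Euclidean measure on $\lambda^\perp$ is $|\lambda|\,dx_1\cdots dx_d$. Since $k+1$ is even, integration over $B$ gives
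$$\mathbb E[\psi(w)+\psi(-w)]=\int_{\mathbb R^d}\bigl(\psi(\lambda)+\psi(-\lambda)\bigr)D_k(\lambda)\,d\lambda'.$$
On each orthant $d\lambda'=|\varpi|\,du$, which proves (9) for $\psi\ge0$. Absolute convergence and the general case follow from $\mathbb E|w|^k<\infty$. ∎

Put $\ell=\lambda_0+\dots+\lambda_d$.

**Lemma 8.** For integers $m\ge0$,
$$\int_{O_p}G_p^{\,m}\,\ell\,D_1|\varpi|\,du=n!\,I_{n,p}(m),\tag{10}$$
and
$$\int_{O_p}h_{p,1}D_1|\varpi|\,du=n\cdot n!\,I_{n,p}(1).\tag{11}$$

*Proof.* Write $G=G_p$, $h=h_{p,1}$, and
$$H=(\partial_i\partial_jh)_{0\le i,j\le d}=(L_\lambda[x_ix_j])_{0\le i,j\le d}.$$
This symmetric matrix has kernel $\mathbb R\lambda$. Expanding the square of a determinant gives $L_\lambda^{\otimes d}[w_0^2]=d!\det(H_{ij})_{1\le i,j\le d}$. The adjugate of $H$ is therefore
$$\operatorname{adj}H=\frac{D_1}{d!}\lambda\lambda^{\mathsf T}.$$

Multiplying $\lambda_i$ by $c$ has the same effect on $G$ as replacing the density of $X_i$ by $c^{-1}e^{-x/c}$. Differentiating at $c=1$ gives
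$$g_i:=\theta_iG=\mathbb E[(X_i-1)\mathbf 1\{\lambda\cdot X>0\}]=\partial_ih-G.$$
Homogeneity gives $\sum g_i=0$. Hence $\sum\partial_ih=nG$ and $g=\Pi\nabla h$, where $\Pi=\mathrm{Id}-\mathbf 1\mathbf 1^{\mathsf T}/n$. The symmetric matrix $M=(\theta_i\theta_jG)_{0\le i,j\le d}$ thus equals $\Pi H\operatorname{diag}(\lambda)$.

Taking adjugates reverses products, and $\operatorname{adj}\Pi=\mathbf 1\mathbf 1^{\mathsf T}/n$. Therefore
$$\operatorname{adj}M=\ell E\,\mathbf 1\mathbf 1^{\mathsf T},\qquad E:=\frac{\varpi D_1}{n!}.$$
In particular, $\operatorname{MA}(G)=\ell E$. By Lemma 7, the function $G^m\operatorname{MA}(G)$ satisfies the hypotheses of Proposition 4. Since $|\varpi|=(-1)^{n-p}\varpi$ on $O_p$, we obtain (10).

For (11), let $M'$ and $g'$ be obtained by deleting the index $0$. They are the Hessian and gradient of $G$ in $u\in\mathbb R^d$. We have $M\mathbf 1=0$ and
$$\lambda^{\mathsf T}M=-\frac{\ell}{n}\mathbf 1^{\mathsf T}H\operatorname{diag}(\lambda)=-\ell g^{\mathsf T}.$$
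Thus $M'(\lambda_i-\lambda_0)_{i\ge1}=-\ell g'$. Since $\det M'=\ell E$, this gives the identity of rational functions
$$\operatorname{adj}(M')g'=-E\,(\lambda_i-\lambda_0)_{i\ge1}.$$

Consider the vector field $\Xi=G\operatorname{adj}(M')g'$ on $\mathbb R^d$. The adjugate of a Hessian has divergence-free columns, and $\lambda\cdot g=h-\ell G$. Hence
$$\operatorname{div}\Xi=g'^{\mathsf T}\operatorname{adj}(M')g'+d\,G\det M'=E\,(n\ell G-h).$$
Both $|\Xi|$ and $|\operatorname{div}\Xi|$ are bounded by a constant times $|\lambda||E|$, which is integrable by Lemma 7. Testing against smooth cutoffs $\chi(u/r)$ and letting $r\to\infty$ gives $\int\operatorname{div}\Xi\,du=0$. Now (11) follows from (10). ∎

## 4. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* The random polytope is almost surely simplicial. For each facet $T$, let $w_T$ be the cross product of its vertices, with the sign chosen so that $w_T\cdot y\ge0$ on the polytope. Coning from an interior point $z$ shows that the volume is $\sum_Tw_T\cdot z$. This expression is affine in $z$, so the identity holds on the whole hyperplane $\sum z_i=1$. Take $z=\mathbf 1/n$, and put
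$$\psi(\lambda)=\frac{\ell}{n}\,\mathbb P(\lambda\cdot X>0)^{N-d}.$$

Let $w_Y$ be the cross product of $d$ independent uniform points of $\Delta_d$. Summing over the possible facets gives
$$V(d,N)=\binom Nd\mathbb E[\psi(w_Y)+\psi(-w_Y)].$$
We may write $w=S_1\cdots S_d\,w_Y$, with independent Gamma factors of mean $n$. Therefore
$$V(d,N)=\binom Nd n^{-d}\,\mathbb E[\psi(w)+\psi(-w)].$$
In (9), the two orthants of constant sign contribute nothing. By symmetry and (10), each of the $\binom np$ orthants with $p$ positive coordinates contributes $d!\,I_{n,p}(N-d)$. ∎

*Proof of Theorem 2.* Let $A$ be an $n\times n$ matrix of independent standard exponentials. Factoring out its row sums gives
$$\mathbb E|\det A|^k=\bigl(n(n+1)\cdots(n+k-1)\bigr)^n\,v_d^{(k)}.$$
For even $k$ the left side is an integer, so (1) holds.

For odd $k$, condition on all rows but the first. The left side becomes $\mathbb E[\psi(w)+\psi(-w)]$ with $\psi(\lambda)=\mathbb E(\lambda\cdot X)_+^k$. By Lemmas 6 and 7, it equals
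$$k!\sum_{p=1}^d(-1)^{n-p}\binom np\int_{O_p}\varpi\,h_{p,k}D_{p,k}\,du.$$
The integrals converge absolutely, and $h_{p,k}D_{p,k}\in\mathcal R_p$ is homogeneous of degree $-n$. Proposition 4 gives the stated formula, and hence (1). ∎

## 5. Proof of Theorem 3

By (2), it suffices to treat $K=\operatorname{conv}(0,e_1,\dots,e_d)$, which has $(d+1)!$ flags.

**Step 1: a matrix identity.** Let $A$ be a $d\times d$ matrix of independent standard exponentials, and let $\nu(A)$ be the number of positive coordinates of $A^{-1}e_1$. We claim that
$$\mathbb E\bigl[|\det A|\,\mathbf 1\{\nu(A)=p\}\bigr]=\binom dp\,d\cdot d!\,I_{d,p}(1),\qquad1\le p\le d-1.\tag{12}$$
The values $\nu=0$ and $\nu=d$ have probability zero, since $A^{-1}e_1$ is a nonzero vector orthogonal to a positive row.

Apply Section 3 with $d$ variables in place of $n$. If $X$ is the first row of $A$ and $w$ is the cross product of the other rows, then $\det A=w\cdot X$ and $A^{-1}e_1=w/(w\cdot X)$. Hence
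$$\mathbb E\bigl[|\det A|\,\mathbf 1\{A^{-1}e_1\in O_p\}\bigr]=\mathbb E[\psi(w)+\psi(-w)],\qquad\psi=h_{p,1}\mathbf 1_{O_p}.$$
Equations (9) and (11), together with symmetry, prove (12).

**Step 2: facets near a vertex.** Call a facet $T$ of $K_N$ *good at $0$* if its defining inequality is $\mu_T\cdot y\ge1$, where
$$\mu_T=(1/z_1,\dots,1/z_d),\qquad0<z_i<1/2.$$
Write $e_1=\sum_rt_ry^r$, where $y^1,\dots,y^d$ are the vertices of $T$. Almost surely all $t_r\ne0$. Call $y^r$ *positive* if $t_r>0$.

Transfer these definitions to the other vertices of $K$ by fixed affine symmetries. A facet that is good at $v$ lies in the region where the barycentric coordinate of $v$ exceeds $1/2$. Facets that are good at different vertices are therefore disjoint. Let $Z_p$ count the good facets with $p$ positive vertices, and let $Z_{\rm bad}$ count the facets that are not good.

To compute $\mathbb EZ_p$, parametrize the vertices of a facet good at $0$ as $y^r=\operatorname{diag}(z)\xi^r$, with $\xi^r\in\Delta_{d-1}$. Give $\Delta_{d-1}$ the coordinate measure, of total mass $1/(d-1)!$. The Jacobian is
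$$|\det(\xi^1,\dots,\xi^d)|\,(z_1\cdots z_d)^{d-1}.$$
The sampling density is $d!$, and the cap cut off by the facet has probability $z_1\cdots z_d$.

The signs of the $t_r$ do not depend on $z$, and they are unchanged when the $\xi^r$ are multiplied by positive scalars. Multiplying uniform $\xi^r$ by independent Gamma variables of shape $d$ produces the columns of $A$. Their means account for the factor $(d!/(d-1)!)^d=d^d$. Thus
$$\mathbb EZ_p=(d+1)\binom Nd\,\mathbb E\bigl[|\det A|\mathbf 1\{\nu(A)=p\}\bigr]\int_{(0,1/2)^d}\Bigl(\prod z_i\Bigr)^{d-1}\Bigl(1-\prod z_i\Bigr)^{N-d}dz.$$
The last integral equals
$$\frac1{(d-1)!}\int_0^{2^{-d}}t^{d-1}(1-t)^{N-d}\bigl(\log(2^{-d}/t)\bigr)^{d-1}dt\sim N^{-d}(\log N)^{d-1},$$
by the substitution $t=x/N$ and dominated convergence. With (12), this gives
$$\frac{\mathbb EZ_p}{(\log N)^{d-1}}\longrightarrow(d+1)\,d\binom dpI_{d,p}(1).\tag{13}$$

The sum of these limits over $p$ is
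$$\frac{d+1}{d!}\,\mathbb E|\det A|=(d+1)\frac{d^d}{d!}v_{d-1}.$$
This is the constant in (3), so
$$\mathbb EZ_{\rm bad}=o\bigl((\log N)^{d-1}\bigr).\tag{14}$$

**Step 3: assigning faces to facets.** Say that a good facet $T$ *owns* a face $F\subseteq T$ if $F$ contains all positive vertices of $T$. Ownership plays the role of the internal angle of $T$ at $F$. We claim that every face has at most $d+1$ owners, and has exactly one if all facets containing it are good.

Let
$$C(F)=\{\mu\in\mathbb R^d:\mu\cdot y\ge1\text{ on }K_N,\ \mu\cdot y=1\text{ on }F\}.$$
If $T$ is good at $0$ and owns $F$, then every $\mu\in C(F)$ satisfies
$$\mu_1=\sum_rt_r\,\mu\cdot y^r\le\sum_rt_r,$$
with equality exactly when $\mu=\mu_T$. Thus $\mu_T$ is the unique maximizer of $\mu_1$ on $C(F)$. So there is at most one owner for each vertex of $K$.

Now suppose that all facets containing $F$ are good. They are good at the same vertex, say $0$. Every valid inequality that is tight on $F$ is a nonnegative combination of the inequalities of these facets. Hence $C(F)$ is the convex hull of their vectors $\mu_T$.

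Choose $T\supseteq F$ such that $\mu_T$ maximizes $\mu_1$ on $C(F)$. Suppose a positive vertex $y^r$ of $T$ is not in $F$. Perturb $\mu_T$ so that its value at $y^r$ increases slightly and its values at the other vertices of $T$ remain $1$. All other sample points satisfy the inequality strictly, so the perturbed vector lies in $C(F)$. Its first coordinate is larger, a contradiction. Thus $T$ owns $F$, and the claim follows.

A good facet with $p$ positive vertices owns $\binom{d-p}{k+1-p}$ faces of dimension $k$. Consequently,
$$\Bigl|f_k(K_N)-\sum_{p=1}^{d-1}\binom{d-p}{k+1-p}Z_p\Bigr|\le(d+1)2^dZ_{\rm bad}.$$
Take expectations, apply (13) and (14), and divide by $(d+1)!(\log N)^{d-1}$. The identity
$$\binom dp\binom{d-p}{k+1-p}=\binom d{k+1}\binom{k+1}p$$
gives Theorem 3. ∎

## 6. Examples and checks

Nothing in this section is used in the proofs.

**The functional $\Lambda$.** Take $d=3$ and $F=\varpi/\prod_{i<2\le j}(\lambda_i-\lambda_j)$. Only $j=1$ contributes to (4). The permutations $213,312,231,321$ have residues $1,1,-1,-1$ and $\kappa=2,2,4,0$, and the other two residues vanish. Since $b_1=(14-3\kappa^2)/36$, we get $\Lambda(F)=2\pi^2/3$. Direct integration gives the same value:
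$$\int_{O_2}F\,du=\int_0^\infty\Bigl(\frac{\log a}{a-1}\Bigr)^2da=\frac{2\pi^2}3.$$

**One separated vertex.** At $\lambda_0=1$ we have $G_1=\prod_{j\ge1}(1-\lambda_j)^{-1}$ and $\operatorname{MA}(G_1)=\varpi\ell G_1^{d+2}$. From (10) and the reflection $\lambda\mapsto-\lambda$,
$$I_{n,1}(m)=\frac{m}{(m+d)(m+d+1)^d},\qquad I_{n,d}(m)=\sum_{j=1}^m(-1)^{j-1}\binom mjI_{n,1}(j).$$
Theorem 1 then gives the known values $V(2,3)=1/12$ and $V(2,4)=1/6$. Theorem 3 gives
$$c_{d,0}=\frac1{(d-1)!\,(d+1)^{d-1}},$$
in agreement with [BB].

**The tetrahedron.** Here $I_{4,1}(1)=I_{4,3}(1)=1/500$. Evaluating (10) for $p=2$ gives
$$I_{4,2}(1)=\frac{217}{40500}-\frac{4\pi^2}{135135}.$$
Theorem 1 then returns $v_3=\frac38\bigl(\frac8{500}+6I_{4,2}(1)\bigr)=\frac{13}{720}-\frac{\pi^2}{15015}$.

**Edges in dimension six.** Beck's computer evaluation of $v_5$ is split according to which vertices a hyperplane separates. By (9) and (11), a fixed split into two and four vertices contributes $\frac5{27}I_{6,2}(1)$. Inserting his value of this contribution in Theorem 3 gives
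$$c_{6,1}=\frac{15132911}{968083200000}-\frac{1394234873\,\pi^2}{4968817517664000}+\frac{811\,\pi^4}{2005604901300}\approx1.2902\cdot10^{-5}.$$
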